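# Stable symmetry breaking in drifting Floquet chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** The ergodic phase of a disordered Floquet chain is expected to break a symmetry of the transfer matrix that generates its spectral form factor (SFF). At fixed local dimension, existing proofs rely on the fine-tuned property of dual unitarity. We give a proof for an open set of qubit circuits, which combine a translation with arbitrary weak gates between unit cells. At time $t$, the leading eigenvalue in each of $t$ symmetry sectors equals one up to an exponentially small error. For a broad class of disorder distributions we also prove a gap to all other eigenvalues, the random-matrix ramp, and long-range order of the clock order parameter, whose amplitude we determine. Finally, we solve a related chain with a sharp transition into the symmetric phase, and show that this phase need not be localised.

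---

Random-matrix spectral correlations are a standard signature of ergodic quantum dynamics, but they are hard to derive when interactions are local. Garratt and Chalker proposed that they reflect a broken symmetry [1, 2]. The average SFF at time $t$ is generated by a spatial transfer matrix, which is invariant under relative time translation of forward and backward paths. They argued that an ergodic chain has $t$ asymptotically degenerate leading eigenvalues and long-range order of a clock variable, whereas a many-body localised (MBL) chain has one dominant eigenvalue. Their evidence was numerical, from chains of up to 12 spins. A parallel picture has been proposed for the Lyapunov exponents of unaveraged transfer matrices [3].

Exact results are of two kinds. Some take the local dimension to infinity [4, 5]. The others use dual unitarity, which makes the spatial evolution unitary and the degeneracy exact [6, 7]. A generic perturbation destroys this property, and its total strength grows with $t$, so ordinary perturbation theory fails at late times. Riddell *et al.* reduced the stability of the dual-unitary result to two assumptions, which they tested numerically [8]. To our knowledge, the degeneracy has not been proved at fixed local dimension in any family that is stable under local perturbations.

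In this Letter we prove it for chains that drift faster than their interactions spread information. Each period includes a translation by one unit cell or, equivalently, the disorder slides along the chain. Such dynamics has a nontrivial index [9] and occurs at the edge of a chiral Floquet phase, where level repulsion [10] and a ramp [11] have been found numerically.

Our ring has $L$ cells, each with two qubits $A_x$ and $B_x$. The Floquet operator is

$$W=\mathsf T\,u_nG_n\cdots u_1G_1u_0 .\tag{1}$$

Here $\mathsf T$ translates by one cell to the right. The layer $u_j$ consists of arbitrary unitaries $u_{j,x}$ within cells. The layer $G_j$ consists of unitaries $G_{j,x}$ on $(B_x,A_{x+1})$, subject only to

$$\|G_{j,x}-1\|\le\epsilon .$$

The parameter $\kappa=n\epsilon$ measures the Lieb-Robinson velocity [12] in units of the drift velocity. The gates need no special structure, and for $n\ge2$ signals can travel against the drift. One example is the weakly coupled Heisenberg circuit of Ref. [1], which numerically is localised, followed by $\mathsf T$.

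The SFF is $K(t)=|\mathrm{Tr}\,W^t|^2$. Contracting the circuit in the space direction gives

$$\mathrm{Tr}\,W^t=\mathrm{tr}[M_L\cdots M_1],\qquad \langle K(t)\rangle=\mathrm{tr}\,\mathcal M^L .\tag{2}$$

For the second formula the cells, with their right bonds, are independent and identically distributed. The averaged transfer matrix is $\mathcal M=\langle\mathrm{Ad}\,M\rangle$, where $\mathrm{Ad}\,M$ is the map $X\mapsto MXM^\dagger$.

Each $M_x$ commutes with the time translation $S$. We call the eigenspace $S=e^{-2\pi i\nu/t}$ sector $\nu$, and write $\lambda(\nu,t)$ for the leading eigenvalue of $\mathcal M$ on matrices within this sector. These are the eigenvalues studied in Ref. [1], and they define a correlation length by $1/\xi(t)=|\ln[\lambda(0,t)/\lambda(1,t)]|$.

**Theorem 1.** *There are absolute constants $\kappa_0,c,C>0$ with the following property. If $0<\kappa\le\kappa_0$ and $t\ge t_0(n)$, then for every choice of gates, every $L$ and every $\nu$,*

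$$C^{-t}e^{-L\kappa^{ct}}\le\big\|M_L\cdots M_1\big|_\nu\big\|\le C^te^{L\kappa^{ct}} .\tag{3}$$

*For every distribution of the gates, $|\lambda(\nu,t)-1|\le\kappa^{ct}$ and $\xi(t)\ge\kappa^{-ct}$.*

The threshold $\kappa_0$ does not depend on $t$, so the theorem describes a fixed model at arbitrarily late times. Equation (3) also shows that the leading Lyapunov exponent in every sector tends to zero, as conjectured for chaotic chains in Ref. [3].

Theorem 1 includes non-interacting circuits, which can have many more eigenvalues near one. To exclude these, we call an ensemble *mixing* if its gates are independent, their distributions do not depend on $x$, and two conditions hold:

1. Each support contains the identity. Every ball of radius $\delta\le1/2$ centred in the support has probability at least a fixed power of $\delta$.
2. The support of $u_{0,x}$ contains all products of one-qubit gates. The supports of $u_{0,x}$ and $G_{1,x}$ each contain an entangling gate.

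For instance, one can take Haar-random $u$ and $G=e^{ih}$, with $h$ uniform among Hermitian matrices of norm at most $\epsilon$. The gates of Ref. [1] also qualify if their couplings $J$ are drawn uniformly from $[0,\epsilon/\pi]$.

The clock order parameter of Ref. [1] can be written as

$$\mathcal C=\mathrm{Ad}\,\tilde Z,\qquad \tilde Z=t^{-1/2}\sum_{s=1}^{t}e^{2\pi is/t}Z_s,$$

where $Z_s$ inserts a Pauli matrix on one $A$ qubit at time $s$. Its two-point function at separation $r$ is

$$\mathcal O_2(r,t)=\mathrm{tr}[\mathcal M^{L-r}\mathcal C^*\mathcal M^r\mathcal C]\,/\,\mathrm{tr}\,\mathcal M^L .$$

Let $\chi(s)$ be the infinite-temperature autocorrelation of $Z$ in the infinite chain, and let $\hat\chi(\omega)=\sum_{s\in\mathbb Z}\langle\chi(s)\rangle e^{i\omega s}$.

**Theorem 2.** *For a mixing ensemble with $\kappa\le\kappa_0$ there are $a,c'>0$ such that, for all sufficiently large $t$:*

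*(i) Each $\lambda(\nu,t)$ is simple in its sector, and all other eigenvalues of $\mathcal M$ have modulus at most $1-t^{-a}$.*

*(ii) For $L\ge t^a$, $\ \big|\ln[\langle K(t)\rangle/t]\big|\le L\kappa^{ct}$.*

*(iii) For $t^a\le r\le\min(L/2,\kappa^{-ct})$, uniformly in $L$,*

$$\mathcal O_2(r,t)=\hat\chi(2\pi/t)^2+O(e^{-c't}),\qquad \hat\chi=1+O(\kappa).\tag{4}$$

Part (ii) gives $\langle K(t)\rangle=t[1+o(1)]$ from times of order $\ln L$ up to $L^{1/a}$. Part (iii) establishes order over exponentially long distances, including when $L\to\infty$ is taken first. It also refines the estimate $\mathcal O_2=1$ of Ref. [1]: the late-time amplitude is the square of the integrated autocorrelation.

The proofs are in the Supplemental Material, and the idea is as follows. A segment shorter than $t$ loses its initial state to the drift, like a forgetful memory channel [13]. Its transfer matrix is therefore almost unitary on the qubits that pass through it. Signals moving against the drift add further indices, whose total weight is exponential in $t$. However, their amplitude for crossing a block of length proportional to $t$ is $\kappa^{ct}$, which overcomes this weight. Such blocks can then be glued together, in a spatial analogue of the decomposition in Ref. [14]. The gap follows from a quantitative form of the commutant argument of Ref. [6].

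We next show that a drifting chain with strong gates can undergo a transition. Give each cell a static qubit and a drifting qutrit with states $\varnothing,0,1$. If the qutrit is in $\varnothing$, a Haar-random $u_x\in\mathrm U(2)$ acts on the qubit. Otherwise the qubit is swapped with the $0,1$ states of the qutrit. The qutrit is then rotated by $v_x$ and moved one cell to the right. The rotation $v_x$ is the identity with probability $p$, and is otherwise Haar-random in $\mathrm U(3)$. All these choices are independent and fixed in time.

**Theorem 3.** *In this chain $\lambda(\nu,t)=1$ for $\nu\ne0$, and*

$$\lim_{t\to\infty}\lambda(0,t)=\max(1,2p).\tag{5}$$

*For $p>1/2$ and large $t$, $\lambda(0,t)$ is simple and all other eigenvalues have modulus at most $1+o(1)$. In every realisation of the infinite chain, the infinite-temperature autocorrelation of every traceless local operator decays exponentially.*

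There is thus a sharp transition at $p=1/2$. Above it the late-time correlation length is $1/\ln(2p)$, which diverges with exponent one. The symmetric phase has the leading-eigenvalue structure that Ref. [1] associates with MBL, although no sample is localised. It arises because, with probability $p^L$, the ring contains an embedded subspace [15] of $2^L$ decoupled states. A unique dominant eigenvalue of the averaged transfer matrix therefore does not by itself imply localisation.

To summarise, we have proved that the symmetry-broken phase proposed in Ref. [1] exists for qubits, and that its degeneracy survives arbitrary weak changes of the gates. For mixing ensembles we have derived the ramp and the long-range order.

The drift is essential to our argument. We have not proved ergodicity of the drift-free circuit of Ref. [1], or the hypothesis of Ref. [8] for brickwork dual-unitary circuits, because there the time axis lies inside the Lieb-Robinson cone. Nor have we treated the MBL phase. It would be interesting to know whether a drift faster than the butterfly velocity suffices for a mixing ensemble, and whether the ramp can be followed towards the Heisenberg time.

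---

# Supplemental material for "Stable symmetry breaking in drifting Floquet chains"

This note contains the proofs, in the following order.

S1 Construction of the transfer matrices.
S2 Estimates for short segments.
S3 The leading eigenvalues (Theorem 1).
S4 The gap and the ramp (Theorem 2, parts i and ii).
S5 Correlations of the order parameter (Theorem 2, part iii).
S6 The solvable transition (Theorem 3).

We write $X\approx Y$ if $\|X-Y\|\le\kappa^{ct}$ for an absolute $c>0$. Multiplying an error by $C^t$ with $C$ absolute, or by a polynomial in $n$ and $t$, preserves this relation once we decrease $c$ and $\kappa_0$ and increase $t_0$. We do this finitely many times. In S4 and S5, $t_0$ may depend on the ensemble. The normalised trace is $\tau$, and $\|X\|_2^2=\tau(X^\dagger X)$.

## S1. CONSTRUCTION OF THE TRANSFER MATRICES

A bond between cells carries $nt$ gates during $t$ periods. Expand each in products of two Pauli matrices, including the identity. A term is a list $\alpha$ of $nt$ Pauli pairs, with coefficient $c_\alpha$. The list of identities is denoted $0$. If $\alpha$ has $|\alpha|$ non-identity entries, put $w_\alpha=\epsilon^{|\alpha|}$. Then

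$$|c_\alpha|\le w_\alpha,\qquad \sum_\alpha w_\alpha=(1+15\epsilon)^{nt}\le2^t .\tag{S1}$$

Take a segment $I$ with cells $1,\dots,\ell$ and dimension $D=4^\ell$. Introduce $t$ registers, each a copy of a cell, with total space $\mathcal H=(\mathbb C^4)^{\otimes t}$. In period $s$ we apply the gates inside $I$, with the Pauli matrices from $\alpha$ and $\beta$ replacing the gates that cross its left and right ends. We then make the *move*

$$\text{register }s\to\text{cell }1\to\cdots\to\text{cell }\ell\to\text{register }s .$$

Let $\mathsf U$ be the unitary for all $t$ periods, and define an operator on $\mathcal H$ by

$$F_I(\beta,\alpha)=\mathrm{Tr}_I\,\mathsf U .$$

We abbreviate $F_I(0,0)$ to $F_I$.

Different moves use different registers. The factors of $\mathsf U$ can therefore be rotated cyclically under $\mathrm{Tr}_I$. For the same reason, operations on neighbouring segments in different periods commute. If $I'$ lies immediately to the right of $I$, this gives

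$$F_{I\cup I'}(\beta,\alpha)=\sum_\gamma c_\gamma F_{I'}(\beta,\gamma)F_I(\gamma,\alpha).\tag{S2}$$

Tracing a register closes its move into a translation of the ring, so $\mathrm{Tr}\,W^t=\sum_\alpha c_\alpha\,\mathrm{tr}\,F_{[1,L]}(\alpha,\alpha)$.

Define a matrix with operator entries

$$[M_I]_{\beta\alpha}=c_\beta\,w_\beta^{-1/2}\,F_I(\beta,\alpha)\,w_\alpha^{1/2},\tag{S3}$$

where $c_\beta$ refers to the bond at the right end of $I$. By Eq. (S2), $M_I$ is the product of the one-cell matrices $M_x$, and Eq. (2) follows. By Eq. (S1), a matrix of the form (S3) has norm at most $2^t\max\|F_I(\beta,\alpha)\|$.

The translation $S$ shifts both the registers and the lists, and commutes with $M_I$. The nonzero eigenvalues of $\mathcal M$ in each sector do not depend on how the gates are split. They are fixed by the traces of $\mathcal M^L$ with time translations inserted, which are closed tensor networks.

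## S2. ESTIMATES FOR SHORT SEGMENTS

In this section the gates may depend on time, and $\mathsf U$ may be cyclically rotated. Put $\theta=4\kappa$.

**Lemma 1.** *Let $O$ act on the first $y$ cells. Evolve it in the Heisenberg picture, backwards through a part of $\mathsf U$ containing $m$ moves. Let $\Delta_j$ be its distance, in operator norm, from the operators supported on the first $j$ cells and the $m$ registers already met. Then*

$$\Delta_j\le e\,(e\theta)^m\,\theta^{\,j+1-y}\,\|O\|,\qquad j\ge0 .\tag{S4}$$

*Proof.* Initially $\Delta_j\le\theta^{j+1-y}\|O\|$. Unitaries within cells, including the boundary Pauli matrices, leave each $\Delta_j$ unchanged. A move shifts supports to the left, so afterwards $\Delta_j'\le\Delta_{j+1}$.

A layer of gates $G$ leaves $\Delta_0$ unchanged. For $j\ge1$, let $O_j$ be a best approximation to the current operator $O$, and write

$$O=O_{j-1}+(O_j-O_{j-1})+(O-O_j).$$

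The first term remains within the first $j$ cells. The second has norm at most $2\Delta_{j-1}$, and leaves these cells only through the gate on bond $(j,j+1)$. Replacing that gate by the identity gives $\Delta_j'\le\Delta_j+4\epsilon\Delta_{j-1}$.

A bound proportional to $\theta^j$ is thus multiplied by $\theta$ at each move and by $1+4\epsilon/\theta=1+1/n$ at each layer. There are at most $n(m+1)$ layers. ∎

Let $F[O]$ denote $F=F_I(\beta,\alpha)$ with an operator $O$ on the cells inserted at some time. Rotate $\mathsf U$ so that the insertion comes last, and set $\hat O=D^{-1}\mathrm{Tr}_I[\mathsf U^\dagger O\mathsf U]$. Note that $\|\hat O\|\le\|O\|$.

**Lemma 2.** *For $\ell\le t/4$, uniformly in the gates and in $\alpha,\beta$:*

*(a) $F^\dagger F\approx1$.*

*(b) $F[O]\approx F\hat O$ for $\|O\|\le1$.*

*(c) If also $\ell\ge t/9$, then $F_I(\beta,\alpha)\approx F_I(\beta,0)\,F_I^{-1}\,F_I(0,\alpha)$.*

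*Proof.* Lemma 1 with $m=t$ and $j=0$ gives

$$\mathsf U^\dagger O\mathsf U\approx1_I\otimes\hat O .\tag{S5}$$

Factors of $D^2\le2^t$ do not affect such estimates. Part (b) follows from $F[O]=\mathrm{Tr}_I[\mathsf U\,\mathsf U^\dagger O\mathsf U]$.

For (a), sum over the $D^2$ Pauli strings $\sigma$ on $I$. Since $1_I\otimes F=D^{-1}\sum_\sigma\sigma\mathsf U\sigma$,

$$F^\dagger F=D^{-1}\sum_\sigma\mathrm{Tr}_I[\mathsf U^\dagger\sigma\mathsf U\,\sigma].$$

The identity string contributes $1$. Every other term is $\approx0$ by Eq. (S5), because $\sigma$ is traceless.

For (c), remove one Pauli matrix $\sigma$ from $\alpha$, leaving a list $\alpha'$. By (b), $F_I(\beta,\alpha)\approx F_I(\beta,\alpha')\hat\sigma$. Since $\sigma$ acts on cell 1, Lemma 1 gives $\Delta_{\ell-1}\le e\theta^{\ell-1}$ throughout its evolution. Deleting one Pauli matrix of $\beta$, which acts on cell $\ell$, therefore changes $\hat\sigma$ by at most $2e\theta^{\ell-1}\approx0$. There are at most $nt$ of these, so we may evaluate $\hat\sigma$ at $\beta=0$.

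Repeating this for all entries of $\alpha$ gives $F_I(\beta,\alpha)\approx F_I(\beta,0)X$, with a contraction $X$ independent of $\beta$. Setting $\beta=0$ and using (a) gives $X\approx F_I^{-1}F_I(0,\alpha)$. ∎

Parts (a) and (b) imply $\|F[O]\|\le2\|O\|$. If one gate $g$ is replaced by another admissible gate $g'$ in every period, we can make the replacement one period at a time. Hence

$$\|F-F'\|\le2t\,\|g-g'\| .\tag{S6}$$

## S3. THE LEADING EIGENVALUES

Divide the chain into blocks of $b=\lfloor t/8\rfloor$ cells, and let $\mathbf M_i$ be the matrix (S3) for block $i$. Lemma 2(c) gives

$$\mathbf M_i=P_iQ_i+E_i,\qquad \|E_i\|\le\eta=\kappa^{ct},$$

where the column $P_i$ and row $Q_i$ have entries

$$[P_i]_\beta=c_\beta w_\beta^{-1/2}F_i(\beta,0),\qquad [Q_i]_\alpha=F_i^{-1}F_i(0,\alpha)\,w_\alpha^{1/2}.$$

Both have norm at most $4\cdot2^{t/2}$, and both commute with time translation. By Eq. (S2),

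$$Q_{i+1}P_i=F_{i+1}^{-1}F_{i,i+1}\approx U_i .\tag{S7}$$

Here $F_{i,i+1}$ belongs to the union of the two blocks, and $U_i$ is the unitary polar factor of $Q_{i+1}P_i$. The approximation follows from Lemma 2(a), and $U_i$ commutes with $S$.

To control arbitrarily long products, factor $\mathbf M_i=\mathsf P_i\mathsf Q_i$ exactly, with

$$\mathsf P_i=\begin{pmatrix}P_i&\sqrt\eta\end{pmatrix},\qquad \mathsf Q_i=\begin{pmatrix}Q_i\\E_i/\sqrt\eta\end{pmatrix}.$$

Then $\mathbf M_N\cdots\mathbf M_1=\mathsf P_NY_{N-1}\cdots Y_1\mathsf Q_1$, where

$$Y_i=\mathsf Q_{i+1}\mathsf P_i=\begin{pmatrix}Q_{i+1}P_i&\sqrt\eta\,Q_{i+1}\\E_{i+1}P_i/\sqrt\eta&E_{i+1}\end{pmatrix}\approx\begin{pmatrix}U_i&0\\0&0\end{pmatrix}.\tag{S8}$$

Let $\zeta\approx0$ bound the error in Eq. (S8). The inequality $\|Y_i\|\le1+\zeta$ gives the upper bound in Eq. (3) for whole numbers of blocks.

For the lower bound, suppose that $\|\psi\|\le\|\phi\|$ and let $(\phi',\psi')=Y_i(\phi,\psi)$. Then

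$$\|\phi'\|\ge(1-2\zeta)\|\phi\|,\qquad\|\psi'\|\le2\zeta\|\phi\|\le\|\phi'\| ,$$

so the estimate can be iterated. Start from $(\phi,0)$, with $\phi\in\mathcal H$ a unit vector in sector $\nu$. Since $Y_N\cdots Y_1=\mathsf Q_{N+1}\mathbf M_N\cdots\mathbf M_2\mathsf P_1$, we obtain

$$\|\mathbf M_N\cdots\mathbf M_2P_1\phi\|\ge C^{-t}(1-2\zeta)^N .$$

The vector $P_1\phi$ lies in sector $\nu$, and the auxiliary blocks $1$ and $N+1$ can be chosen freely. This proves the lower bound. An incomplete block has norm at most $2^{t+1}$, so removing or completing it extends both bounds to all $L$.

The map $\mathcal M$ is positive on the matrices of sector $\nu$. Its spectral radius there is therefore an eigenvalue [16], and equals

$$\lambda(\nu,t)=\lim_{L\to\infty}\big\langle\|M_L\cdots M_1|_\nu\|_2^2\big\rangle^{1/L}.$$

The remaining claims of Theorem 1 follow from Eq. (3), after decreasing $c$. ∎

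Equation (S8) also shows that, when $N\ge2$ is bounded by a power of $t$,

$$\mathbf M_N\cdots\mathbf M_1\approx P_N\,U_{N-1}\cdots U_1\,Q_1 .\tag{S9}$$

## S4. THE GAP AND THE RAMP

Denote the two qubits of register $s$ by $A_s$ and $B_s$. A *uniform layer* applies the same two-qubit gate to all pairs $(A_s,B_s)$, or to all pairs $(B_{s+1},A_s)$. Let $\Pi$ be the orthogonal projection of operators on $\mathcal H$ onto the span of $1,S,\dots,S^{t-1}$.

**Lemma 3.** *For large $t$, if $\|[g,X]\|_2\le\delta$ for every uniform layer $g$, then $\|X-\Pi X\|_2=O(t^3\delta)$.*

*Proof.* A product of $m$ layers has commutator at most $m\delta$ with $X$. The two swap layers together shift the $A$ and $B$ qubits in opposite directions. Hence, for any $k$, a gate can be applied to all pairs $(A_{s+k},B_s)$ using $O(t)$ layers.

Fix Pauli matrices $\sigma$ for the $A$ qubits and $\mu$ for the $B$ qubits. For $\Lambda\subset\mathbb Z_t$, put

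$$H_\Lambda=\sum_s\mu_s\prod_{k\in\Lambda}\sigma_{s+k}.$$

A controlled Pauli gate maps $\mu_s$ to $\sigma_{s+k}\mu_s$ and fixes $\sigma_{s+k}$. Conjugating $e^{i\varphi\sum_s\mu_s}$ by such gates expresses $e^{i\varphi H_\Lambda}$ as $O(t^2)$ layers. The function $e^{i\varphi H_\Lambda}Xe^{-i\varphi H_\Lambda}-X$ is a trigonometric polynomial in $\varphi$ of degree at most $2t$. Bernstein's inequality for its derivative gives

$$\|[H_\Lambda,X]\|_2=O(t^3\delta).\tag{S10}$$

Label the $\sigma$ basis of the $A$ qubits by strings $\mathbf a\in\{\pm1\}^t$, and write $X_{\mathbf{aa}'}$ for the corresponding blocks of $X$, which act on $B$. With $e_\Lambda(\mathbf a)=\prod_{k\in\Lambda}a_k$,

$$[H_\Lambda,X]_{\mathbf{aa}'}=\sum_se_\Lambda(S^{-s}\mathbf a)\,\mu_sX_{\mathbf{aa}'}-\sum_se_\Lambda(S^{-s}\mathbf a')\,X_{\mathbf{aa}'}\mu_s .$$

Under the uniform average over $\Lambda$, the functions $e_\Lambda$ of distinct strings are orthonormal. Call $\mathbf a$ *primitive* if its $t$ translates are distinct. For primitive $\mathbf a$ there are two cases.

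- If $\mathbf a'$ is not a translate of $\mathbf a$, the mean squared norm of this block is at least $t\|X_{\mathbf{aa}'}\|_2^2$.
- If $\mathbf a=S^k\mathbf a'$, it equals $\sum_s\|[\mu_s,X_{\mathbf{aa}'}S_B^{-k}]\|_2^2$, where $S_B$ shifts only the $B$ qubits.

In the second case, sum over the three choices of $\mu$ and expand in Pauli strings. The result is at least the squared distance of $X_{\mathbf{aa}'}$ from the multiples of $S_B^k$. Let $\Theta_A^\sigma$ project onto primitive strings. Equation (S10) now implies

$$\Theta_A^\sigma X=\sum_kD_kS^k+O(t^3\delta),\tag{S11}$$

with errors measured in $\|\cdot\|_2$. Each $D_k$ acts only on $A$, is diagonal, and is supported on primitive strings.

Exchanging $A$ and $B$, and using the $Z$ basis on $B$, similarly gives $\Theta_BX=\sum_kD_k'S^k+O(t^3\delta)$. Comparing the two expressions for $\Theta_A^\sigma\Theta_BX$,

$$\sum_k\big(D_k\otimes\Theta_B-\Theta_A^\sigma\otimes D'_k\big)S^k=O(t^3\delta).$$

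The terms of this sum are mutually orthogonal. Let $d_k$ be the mean of $D_k'$ over primitive strings, which make up at least half of all strings. Averaging over these strings gives $\sum_k\|D_k-d_k\Theta_A^\sigma\|_2^2=O(t^6\delta^2)$. Therefore

$$\Theta_A^\sigma\Big(X-\sum_kd_kS^k\Big)=O(t^3\delta),$$

where the numbers $d_k$ do not depend on $\sigma$.

It remains to show that $\sum_\sigma\Theta_A^\sigma\ge1/2$, with the sum over the three Pauli matrices. Write $1-\Theta_A^\sigma=E^\sigma+N^\sigma$, where

$$E^\sigma=\prod_{s=1}^{t/2}\tfrac12\big(1+\sigma_s\sigma_{s+t/2}\big)$$

for even $t$, and $E^\sigma=0$ for odd $t$. The three $E^\sigma$ commute and have product zero, so their sum is at most 2.

The projector $N^\sigma$ contains only strings of period at most $t/3$, so its rank is at most $t2^{t/3}$. The rank of $E^\sigma$ is at most $2^{t/2}$. Since the three bases are mutually unbiased, $\|N^\sigma E^{\sigma'}\|$ and $\|N^\sigma N^{\sigma'}\|$ are $O(t2^{-t/12})$ for $\sigma\ne\sigma'$. Thus $Y=\sum_\sigma(1-\Theta_A^\sigma)$ satisfies $Y^2\le2Y+o(1)$, and so $\|Y\|\le2+o(1)$. ∎

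**Lemma 4.** *For a mixing ensemble there is $r_0$, bounded by a power of $t$, such that*

$$\mathcal M^{r_0}\approx\mathcal R:=\langle\mathrm{Ad}\,P\rangle\,\Pi\,\langle\mathrm{Ad}\,Q\rangle .\tag{S12}$$

*Proof.* Take $N$ odd in Eq. (S9). In the interior of each even block $i$, choose a *window* consisting of two adjacent cells and the three bonds touching them. Condition on all gates outside the windows. The factors $V_i=U_iU_{i-1}$ are then independent, and

$$V_i\approx F_{i+1}^{-1}\,F_{i,i+1}\,F_i^{-1}\,F_{i-1,i}.\tag{S13}$$

Set every gate in the window to the identity, except for one $u_{0,x}$ or the central $G_{1,x}$. The window then contributes exactly $S^2g$, where $g$ is a uniform layer of that gate. The two choices give the two types of layer.

The outer bonds of the window are now trivial, so by Eq. (S2) each of the last three factors in Eq. (S13) splits there. The parts supplied by $F_i^{-1}$ cancel against their neighbours, leaving

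$$V_i\approx U'S^2g\,U'' .$$

By Lemma 2(a) we can take $U'$ and $U''$ to be unitary. They commute with $S$ and do not depend on $g$.

Let $\|X\|_2=1$ and $\Pi X=0$. Then $X'=U''XU''^\dagger$ has the same properties. Any entangling gate, together with one-qubit gates, generates a CNOT exactly [17], and three CNOTs suffice for any two-qubit gate [18]. By condition 2, every uniform layer is therefore, up to a phase, a product of boundedly many layers available in the window. Lemma 3 supplies an available layer $g$ for which $\|[g,X']\|_2$ is at least of order $t^{-3}$.

The window configurations giving $g$ and $1$ thus produce values of $V_iXV_i^\dagger$ that differ by at least this order. By Eq. (S6), the separation persists if each window gate changes by at most $t^{-5}$. By condition 1, both neighbourhoods have probability at least an inverse power of $t$. If $\tilde V_i$ is an independent copy of $V_i$, it follows that

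$$1-\|\langle V_iXV_i^\dagger\rangle\|_2^2=\tfrac12\big\langle\|V_iXV_i^\dagger-\tilde V_iX\tilde V_i^\dagger\|_2^2\big\rangle\ge t^{-a_0},$$

where the averages are over the window, and $a_0$ does not depend on $X$ or on the conditioning.

Each $\mathrm{Ad}\,V_i$ fixes the range of $\Pi$ pointwise and preserves its orthogonal complement. For $N$ of order $t^{a_0+2}$, the conditional average of $\mathrm{Ad}(U_{N-1}\cdots U_1)$ is therefore $\approx\Pi$. The end factors $P_N$ and $Q_1$ are independent of each other and of the windows. Averaging Eq. (S9) proves the lemma with $r_0=Nb$. ∎

The map $\mathcal R$ vanishes on matrices connecting different sectors. Its restriction $\mathcal R_\nu$ to sector $\nu$ has rank at most one and norm at most $C^t$. With $\rho=\mathrm{tr}\,\mathcal R_\nu$,

$$(z-\mathcal R_\nu)^{-1}=\frac1z+\frac{\mathcal R_\nu}{z(z-\rho)} .$$

This is bounded by $C^t$ when $z$ is at least $1/10$ from both $0$ and $\rho$. By Eq. (S12), the resolvent of $\mathcal M^{r_0}$ exists there and is $\approx$ that of $\mathcal R_\nu$. Theorem 1 supplies an eigenvalue $\lambda(\nu,t)^{r_0}\approx1$, so $|\rho-1|\le1/5$.

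Now integrate the resolvents around $|z|=1/2$. Exactly one eigenvalue of $\mathcal M^{r_0}$ lies outside this circle in each sector, and there are none between different sectors. This proves part (i). The same integral shows that the spectral projector of $\lambda(\nu,t)$ satisfies

$$\mathcal P_\nu\approx\mathcal R_\nu ,\tag{S14}$$

and that the remaining part of $\mathcal M^{kr_0}$ has norm at most $C^t2^{-k}$.

Powers of $\mathcal M$ below $r_0$ are bounded by $C^t$, by Eq. (3), and the dimension of $\mathcal M$ is exponential in $t$. For $m\ge t^2r_0$ and large $t$ we therefore have, in trace norm,

$$\Big\|\mathcal M^m-\sum_\nu\lambda(\nu,t)^m\mathcal P_\nu\Big\|_1\le\kappa^t\,2^{-m/(2r_0)}\le\kappa^t\min_\nu\lambda(\nu,t)^m .\tag{S15}$$

Choose $a$ so that $t^a\ge t^2r_0$. Taking the trace at $m=L$ and applying Theorem 1 proves part (ii). ∎

## S5. CORRELATIONS OF THE ORDER PARAMETER

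The operator $\tilde Z$ acts on the registers at one bond, and maps sector $\nu$ to sector $\nu+1$. Write $\lambda_\nu=\lambda(\nu,t)$. For $t^a\le r\le L/2$, Eq. (S15) gives

$$\mathcal O_2(r,t)\approx\frac{\sum_\nu\lambda_\nu^L\,(\lambda_{\nu+1}/\lambda_\nu)^rf_\nu}{\sum_\nu\lambda_\nu^L},\qquad f_\nu=\mathrm{tr}[\mathcal P_\nu\mathcal C^*\mathcal P_{\nu+1}\mathcal C].$$

After decreasing $c$, the ratio $(\lambda_{\nu+1}/\lambda_\nu)^r$ is $\approx1$ throughout the range of part (iii). It remains to evaluate $f_\nu$.

By Eq. (S14) we may replace $\mathcal P_\nu$ by $\mathcal R_\nu$. Their difference has rank at most two, so the trace introduces no dimensional factor. Let $\tau_\nu$ be the normalised trace over sector $\nu$ of $\mathcal H$. The projection $\Pi$ replaces an operator $X$ by $\tau_\nu(X)$ in each sector, and so

$$f_\nu\approx\langle\tau_\nu(\Gamma^\dagger\Gamma)\rangle\,\langle\tau_{\nu+1}(\Gamma'^\dagger\Gamma')\rangle,\qquad \Gamma=Q_2\tilde ZP_1,\quad\Gamma'=Q_2\tilde Z^\dagger P_1 .\tag{S16}$$

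Inserting $Z_s$ between the blocks is the same as inserting $Z$ on cell $b+1$ just after move $s$. Equation (S7) and Lemma 2(b) give

$$\Gamma\approx U_1\,t^{-1/2}\sum_se^{2\pi is/t}\hat Z_s .\tag{S17}$$

By Lemma 1 with $y=b+1$ and $m=2b$, each $\hat Z_s$ is $\approx$ an operator on $2b$ consecutive registers.

Suppose that $X$ acts on $m$ registers and $k\ne0$. Tracing the other registers from $S^kX$ closes at most $(t-m)/2$ cycles, so $|\tau(S^kX)|\le2^{m-t}\|X\|$. Apply this to $X=1$ and to $X=\hat Z_{s'}\hat Z_s$, for which $m\le t/2$. Since sector projectors are Fourier sums of the $S^k$, we may replace the sector traces by $\tau$ in Eq. (S16), with an exponentially small error.

Next take two insertions at cyclic separation $0\le s-s'\le t/2$. Evolve the later one backwards to time $s'$, and then evolve both through $2b$ further moves. No register is used twice, and the second evolution preserves the trace of their product. Hence $\tau(\hat Z_{s'}\hat Z_s)$ is $\approx$ the autocorrelation of $Z$ in the segment at lag $s-s'$.

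For lags below $(b-1)/(n+1)$, the strict light cone does not reach the ends of the segment, and this autocorrelation equals $\chi(s-s')$. At any lag $m$, Lemma 1 with $j=y-1$ bounds it by $e(e\theta)^m$, because $Z$ on cell $y$ is orthogonal to all operators that act trivially there. The same bound holds for $\chi(m)$, by taking a sufficiently long segment.

Substituting in Eq. (S17), and using $\chi(-s)=\chi(s)$, shows that each factor in Eq. (S16) equals $\hat\chi(2\pi/t)+O(e^{-c't})$. Finally $\chi(0)=1$, so

$$|\hat\chi-1|\le2e\sum_{m\ge1}(e\theta)^m=O(\kappa).$$

This proves part (iii). ∎

## S6. THE SOLVABLE TRANSITION

No gate crosses a bond in this model, so $M$ acts only on $t$ qutrit registers. Put $|\Omega\rangle=|\varnothing\rangle^{\otimes t}$.

Consider a string with at least one register different from $\varnothing$. The trace over the static qubit passes the content of each such register to the next one in cyclic order, applying $u$ once for each $\varnothing$ in between. This operation is unitary on the orthogonal complement of $|\Omega\rangle$. On $|\Omega\rangle$ the trace gives $\mathrm{Tr}\,u^t$. Including the rotation and the move,

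$$M=M_0+(\mathrm{Tr}\,u^t)\,v^{\otimes t}|\Omega\rangle\langle\Omega|,\qquad M_0^\dagger M_0=1-|\Omega\rangle\langle\Omega| .$$

Since $|\Omega\rangle$ lies in sector 0, $M$ is unitary in all other sectors, and there $\lambda(\nu,t)=1$. For $t\ge2$ we have $\langle|\mathrm{Tr}\,u^t|^2\rangle=2$. Thus $\langle M^\dagger M\rangle\ge1$, which implies $\lambda(0,t)\ge1$.

Every entry of $M_0$ has degree less than $t$ in $u$, so the average over the phase of $u$ removes the cross terms in $\mathcal M$. Hence

$$\mathcal M(X)=\mathcal M_0(X)+2\langle\Omega|X|\Omega\rangle\,\varrho,\qquad \varrho=p|\Omega\rangle\langle\Omega|+(1-p)\frac{P_{\rm sym}}{d}.$$

Here $\mathcal M_0=\langle\mathrm{Ad}\,M_0\rangle$ is a contraction, and $P_{\rm sym}$ projects onto the symmetric subspace, of dimension $d=(t+1)(t+2)/2$. By the determinant formula for a rank-one perturbation, the eigenvalues with $|\lambda|>1$ are the zeros, with multiplicity, of

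$$1-2\sum_{m\ge0}g_m\lambda^{-m-1},\qquad g_m=\langle\Omega|\mathcal M_0^m(\varrho)|\Omega\rangle .$$

We have $g_0=p+(1-p)/d$. The positive map $\mathcal M_0$ annihilates $|\Omega\rangle\langle\Omega|$ and satisfies $\mathcal M_0(1)\le1$, so $0\le g_m\le1/d$ for $m\ge1$. As $t\to\infty$ the function above therefore converges to $1-2p/\lambda$, uniformly on $|\lambda|\ge1+\delta$ for every $\delta>0$. Rouché's theorem gives the spectral claims of Theorem 3.

For the dynamical claim, fix any realisation. In the Heisenberg picture, an operator supported on cells up to $x$ remains so. After each translation it acts trivially on the qutrit at $x$. A traceless operator on the static qubit at $x$ then stays there only in the component where that qutrit is $\varnothing$. The $\|\cdot\|_2$ norm of the part acting nontrivially on cell $x$ consequently falls by a factor $3^{-1/2}$ in each subsequent period.

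Now project the evolution onto a finite interval. Components that leave it on the left never contribute again, so the projected evolution is given by powers of a single matrix. This matrix is block triangular with respect to the rightmost cell on which an operator acts. On traceless operators its spectral radius is at most $3^{-1/2}$, and all their autocorrelations decay exponentially. ∎
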